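# Fixed Price of Groups and Fine Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a dichotomy for countably infinite groups. Either the group has fixed price 1, or any finitely many of its infinite amenable subgroups are conjugate into proper subgroups whose coned-off Cayley graphs are fine in the sense of Bowditch. It follows that every infinite boundedly generated group has fixed price 1, and so does every countable group of infinite exponent that satisfies a law. We also show that a group has cost 1 if it is a product of finitely many finitely generated subgroups of infinite index.

## §1. Introduction

Let $\Gamma$ be a countably infinite group with an essentially free measure-preserving right action on a standard probability space $(X,\mu)$. By a **graph** on $X$ we mean a measurable symmetric set $E$ of pairs $(x,x\gamma)$ with $\gamma\ne1$. Its **cost** $|E|$ is half the expected degree of a point. For a subgroup $H\le\Gamma$, let $c(H)$ be the infimum of $|E|$ over the graphs in which almost every $H$-orbit lies in a single component.

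Thus $c(\Gamma)$ is the cost of the action, as in Gaboriau (2000). Since paths may leave an $H$-orbit, $c(H)$ is at most the cost of the action restricted to $H$. For infinite $H$ we have $c(H)\ge1$, with equality when $H$ is amenable, by Ornstein and Weiss (1980). The group $\Gamma$ has **fixed price 1** if $c(\Gamma)=1$ for all such actions, and **cost 1** if the infimum over actions is 1.

Lyons (2013) showed that if a finitely generated group does not have fixed price 1, then percolation on each of its Cayley graphs has a phase with infinitely many infinite clusters. The two questions behind that result have since been answered. OpenAI (2026a) established such a phase for bond percolation on all non-amenable Cayley graphs, and OpenAI (2026b) constructed a group of cost 1 without fixed price.

It remains to understand which groups have fixed price 1. The known sufficient conditions include the weak normality criterion of Gaboriau (2000) and inner amenability (Tucker-Drob (2020)). Higher-rank lattices and direct products were treated by Frączyk, Mellick, and Wilkens (2023) and Khezeli (2025). Bevilacqua and Bowen (2025) and Slutsky (2026) gave general criteria in terms of metrics and product sets.

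Here we show that a group without fixed price 1 has half of the structure of a relatively hyperbolic group. Given subgroups $P_1,\dots,P_l$ of any group $G$ and a finite set $S\subset G$, the **coned-off Cayley graph** $K(P_1,\dots,P_l;S)$ is the simple graph on
$$G\sqcup G/P_1\sqcup\dots\sqcup G/P_l$$
in which each $\gamma\in G$ is joined to $\gamma s$ for $s\in S\setminus\{1\}$ and to every $\gamma P_j$. We call the elements of $G$ **group vertices** and the cosets **cone vertices**. A graph is **fine** if any two vertices are joined by only finitely many simple paths of each length. The family $P_1,\dots,P_l$ is **fine** if $K(P_1,\dots,P_l;S)$ is fine for every finite $S$, and a subgroup is fine if it forms a fine family by itself. Relative hyperbolicity, in the formulation of Bowditch (2012), asks that such a graph be both fine and hyperbolic.

**Theorem 1.1.** *Let $H_1,\dots,H_k$ be infinite subgroups of $\Gamma$ such that*
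$$\sum_{i=1}^k\big(c(H_i)-1\big)<c(\Gamma)-1 .$$
*Then there is a fine family $P_1,\dots,P_l$ of infinite proper subgroups of $\Gamma$ such that every $H_i$ is contained in a conjugate of some $P_j$.*

When $\Gamma$ does not have fixed price 1, this applies to any finitely many infinite subgroups of fixed price 1. Fine subgroups are almost malnormal, so the case $k=1$ contains the weak normality criterion. Almost malnormality restricts only relations of the form $u^{-1}hu=h'$, while fineness restricts relations of every length. This is what gives the following applications.

A group is **boundedly generated** if it is a product of finitely many cyclic subgroups. Extending work of Abért, Jaikin-Zapirain, and Nikolov (2011), Shusterman (2016) showed that the infinite residually finite ones have vanishing rank gradient, and hence cost 1. We obtain fixed price, with no assumption of residual finiteness.

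**Corollary 1.2.** *If $\Gamma=H_1H_2\cdots H_m$ for subgroups $H_i$, then*
$$c(\Gamma)-1\le\sum_{i:\,|H_i|=\infty}\big(c(H_i)-1\big).$$
*In particular, every infinite boundedly generated group has fixed price 1, as does every countably infinite group that is a product of finitely many amenable subgroups.*

If we may choose the action, then the factors need not have small cost.

**Theorem 1.3.** *If $\Gamma$ is a product of finitely many finitely generated subgroups of infinite index, then $\Gamma$ has cost 1.*

By Gaboriau (2002), no group with positive first $\ell^2$-Betti number is such a product.

A **mixed identity** of a group $G$ is a non-trivial element $w(z)$ of $G*\langle z\rangle$ such that $w(g)=1$ for all $g\in G$. Hull and Osin (2016) proved that an acylindrically hyperbolic group has none once its maximal finite normal subgroup is factored out. Cost gives the same conclusion.

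**Theorem 1.4.** *Every countably infinite group $\Gamma$ has at least one of the following properties:*

1. *$\Gamma$ has fixed price 1;*
2. *$\Gamma/N$ has no mixed identity, for some finite normal subgroup $N$;*
3. *the amenable subgroups of $\Gamma$ are finite and of bounded order.*

**Corollary 1.5.** *A countably infinite group that satisfies a non-trivial law has fixed price 1 if it has infinite exponent, or is residually finite, or is a 2-group.*

For example, every infinite free Burnside group $B(m,2^k)$ has fixed price 1. We do not decide the case of large odd exponent. For those groups, Donoso-Echenique and Silva (2026) proved cost 1 and asked about fixed price. Nor do we settle Gaboriau's question of whether the infimal cost always exceeds the first $\ell^2$-Betti number by exactly 1.

As in Lyons (2013), the proof of Theorem 1.1 combines site percolation, Gaboriau's induction formula and the theorem of Abért and Weiss (2013). The percolation now takes place on the coned-off graph. Donoso-Echenique and Silva (2026) joined cosets by percolating along many disjoint relations of bounded length, in groups of bounded exponent with finite centralizers. We use the same device, but we enlarge the subgroups until it can no longer be applied, so that no hypothesis on the relations is needed.

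## §2. Proof

We use three standard facts.

**(a)** If $Z\subseteq X$ and $f,g\colon Z\to X$ are measurable with $f(x),g(x)\in x\Gamma$, then the edges $\{f(x),g(x)\}$ for $x\in Z$, with loops omitted, form a graph of cost at most $\mu(Z)$. To see this, partition $Z$ into sets on which $f$ and $g$ are translations.

**(b)** If $H$ is infinite, then there are sets of arbitrarily small measure that meet almost every $H$-orbit.

**(c)** Let $A$ meet almost every component of a graph $E$ of finite cost, and let $\delta>0$. Then some graph of cost less than $|E|-1+\mu(A)+\delta$ connects any two points of $A$ that are connected in $E$. This is Proposition II.6 of Gaboriau (2000).

The first lemma holds in any group, countable or not; compare Section 2 of Bowditch (2012).

**Lemma 2.1.** *If $K(P_1,\dots,P_l;S)$ is not fine, then for some $\ell$, two distinct cone vertices are joined by infinitely many paths of length at most $\ell$, no two of which share a group vertex.*

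*Proof.* Let $\ell$ be least such that some vertices $u,v$ are joined by infinitely many simple paths of length at most $\ell$. Then $u\ne v$. Suppose that a third vertex $w$ lay on infinitely many of these paths. Cutting them at $w$ would give infinitely many shorter simple paths from $u$ to $w$ or from $w$ to $v$, contrary to the choice of $\ell$. Hence we can choose, one at a time, infinitely many of the paths with disjoint interiors. In particular, $u$ and $v$ have infinite degree, so they are cone vertices. ∎

**Lemma 2.2.** *For all $\epsilon\in(0,1)$ and $\ell$, there is $M=M(\epsilon,\ell)$ with the following property. If $V_1,\dots,V_M\subset\Gamma$ are disjoint sets of size at most $\ell$, then there is a measurable $B\subseteq X$ such that both $B$ and*
$$Z:=\{x : xV_m\not\subseteq B\text{ for every }m\le M\}$$
*have measure less than $\epsilon$.*

*Proof.* Put $p:=\epsilon/2$ and choose $M$ with $(1-p^\ell)^M<\epsilon/2$. Let $V:=\{1\}\cup V_1\cup\dots\cup V_M$. Abért and Weiss (2013) proved that every free action of a countably infinite group weakly contains the Bernoulli actions. Hence there is a set $B$ for which the law of $\{\gamma\in V: x\gamma\in B\}$ is at total variation distance less than $\epsilon/2$ from Bernoulli($p$) site percolation on $V$. In that percolation, the events that $V_m$ is entirely open are independent, and each has probability at least $p^\ell$. ∎

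*Proof of Theorem 1.1.* By (b), (c) and the hypothesis, there are sets $A_1,\dots,A_k$ and a graph $E$ with
$$|E|<c(\Gamma)-1 \tag{2.1}$$
such that $A_i$ meets almost every $H_i$-orbit in a non-empty set lying in one component of $E$.

Let $W:=\Gamma/H_1\sqcup\dots\sqcup\Gamma/H_k$. For $u=\gamma H_i\in W$, put
$$A(x,u):=A_i\cap x\gamma H_i .$$
For almost every $x$, each of these sets is non-empty and lies in one component of $E$. Moreover, $A(x,\gamma u)=A(x\gamma,u)$. Using an enumeration of $H_i$, choose a point $a_i(x)\in A(x,H_i)$ measurably.

For $u,v\in W$, write $u\approx v$ if for every $\epsilon>0$ there is a graph $F$ with $|F|<\epsilon$ such that $A(x,u)$ and $A(x,v)$ lie in the same component of $E\cup F$ for almost every $x$. This is a $\Gamma$-invariant equivalence relation. Since $W$ is countable, for each $\epsilon$ a single graph $F_\epsilon$ of cost less than $\epsilon$ serves for all equivalent pairs.

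Every $\Gamma$-orbit of $\approx$-classes contains the class of one of the cosets $H_i$. Renumber so that the classes of $H_1,\dots,H_l$ represent each orbit exactly once. For $j\le l$, let $P_j$ be the stabilizer of the class of $H_j$. Then for $i,j\le l$,
$$\alpha H_i\approx\beta H_j\quad\Longleftrightarrow\quad i=j\ \text{ and }\ \alpha P_i=\beta P_i. \tag{2.2}$$
Each subgroup $H_i$ stabilizes the class of its own trivial coset. Hence every $P_j$ is infinite, and every $H_i$ lies in a conjugate of some $P_j$.

We next show that the $P_j$ are proper. If $P_j=\Gamma$, then $A_j\cap x\Gamma$ lies in one component of $E\cup F_\epsilon$ for almost every $x$. Adding the edges $\{x,a_j(x)\}$ then connects almost every orbit. By (a), $c(\Gamma)\le|E|+\epsilon+1$ for every $\epsilon$, contradicting (2.1).

Finally, suppose that $K(P_1,\dots,P_l;S)$ is not fine for some finite $S$. Let $\alpha P_i$ and $\beta P_j$ be the distinct cone vertices given by Lemma 2.1. Fix $\epsilon$, take $M(\epsilon,\ell)$ of the paths between them, and apply Lemma 2.2 to their sets of group vertices to obtain $B$ and $Z$. Let $F'$ consist of the edges

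- $\{b,bs\}$ for $b\in B$ and $s\in S$;
- $\{b,a_t(b)\}$ for $b\in B$ and $t\le l$;
- $\{a_i(x\alpha),a_j(x\beta)\}$ for $x\in Z$.

By (a), $|F'|\le(|S|+l+1)\epsilon$.

We claim that $A(x,\alpha H_i)$ and $A(x,\beta H_j)$ lie in the same component of $E\cup F_\epsilon\cup F'$ for almost every $x$. For $x\in Z$, an edge of the third kind joins them. For $x\notin Z$, one of the paths satisfies $x\gamma\in B$ at all its group vertices $\gamma$. Assign to each group vertex $\gamma$ of this path the component of $x\gamma$. Assign to each cone vertex $\gamma P_t$ the component containing $A(x,\gamma H_t)$, which does not depend on the representative $\gamma$, by (2.2) and the choice of $F_\epsilon$. The edges of the first two kinds ensure that consecutive vertices are assigned the same component. This proves the claim.

Since $\epsilon$ was arbitrary, $\alpha H_i\approx\beta H_j$. By (2.2), the two cone vertices coincide, a contradiction. ∎

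## §3. Products

We use fineness through a version of the large-angle argument for relatively hyperbolic groups; see Bowditch (2012) and Dahmani, Guirardel, and Osin (2017). No hyperbolicity is needed for words of bounded length. From now on, paths need not be simple unless we say so.

Let $P_1,\dots,P_l$ be a fine family in any group $G$. Put $P:=P_1$ and $K:=K(P_1,\dots,P_l;S)$. Let $\Sigma_n$ be the set of $h\in P$ that are joined to $1$ in $K$ by a path of length at most $n$ avoiding the cone vertex $P$. Each such $h$ is the penultimate vertex of a simple path of length at most $n+1$ from $1$ to the cone vertex $P$. Hence $\Sigma_n$ is finite.

**Lemma 3.1.** *Let $r\ge1$ and $D\ge0$, and let*
$$\gamma=c_0h_1c_1\cdots h_rc_r,$$
*where $c_j\in S\cup\{1\}$ for all $j$, $c_j\notin P$ for $0<j<r$, and $h_j\in P\setminus\Sigma_{3r+D+1}$. Then the $r$ cone vertices $v_j:=c_0h_1\cdots c_{j-1}P$ are distinct, and every path of length at most $D$ from $1$ to $\gamma$ visits all of them.*

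*Proof.* Put $\gamma_j:=c_0h_1\cdots c_{j-1}$. The word spells a path $\pi$ of length at most $3r+1$ from $1$ to $\gamma$, in which $h_j$ is read as the passage $\gamma_j,v_j,\gamma_jh_j$. A closed path of length at most $3r+D+1$ that contains this passage must visit $v_j$ a second time. Otherwise, the rest of the closed path, translated by $\gamma_j^{-1}$, would show that $h_j\in\Sigma_{3r+D+1}$.

Suppose that $v_i=v_j$ with $i<j$ and $j-i$ minimal. Since $c_i\notin P$, we have $j>i+1$. The part of $\pi$ from $v_i$ to $v_j$ is then a closed path that visits $v_{i+1}$ only once, which is impossible. So the $v_j$ are distinct. If a path of length at most $D$ from $1$ to $\gamma$ missed $v_j$, then together with $\pi$ it would form a closed path visiting $v_j$ only once. ∎

*Proof of Corollary 1.2.* At least one $H_i$ is infinite. If the inequality fails, apply Theorem 1.1 to the infinite $H_i$, so that each lies in some $t_iP_jt_i^{-1}$. Let $S$ contain the $t_i$, all the finite $H_i$, and an element $s\notin P:=P_1$. Every element of every $H_i$ is within distance 4 of $1$ in $K$, so every element of $\Gamma$ is within distance $D:=4m$ of $1$.

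Put $r:=D+1$. As $P$ is infinite, we can choose $h\in P\setminus\Sigma_{3r+D+1}$. By Lemma 3.1, a path of length at most $D$ from $1$ to $(hs)^r$ visits $D+1$ distinct cone vertices, which is absurd. ∎

For Theorem 1.3 we percolate on cosets. That long-range order singles out finitely many clusters goes back to Lyons and Schramm (1999); we use the Hilbert space argument of Ioana, Kechris, and Tsankov (2009). Hutchcroft and Pete (2020) used such clusters to bound the cost of Kazhdan groups.

*Proof of Theorem 1.3.* Write $\Gamma=H_1\cdots H_m$, where $H_i$ has infinite index and a finite generating set $S_i$. Let $W:=\bigsqcup_i\Gamma/H_i$ and $p\in(0,1)$. Take $X:=\{0,1\}^W\times[0,1]^\Gamma$, with the product of Bernoulli($p$) and Lebesgue measures and the action $(x\gamma)(u):=x(\gamma u)$. This action is essentially free. It is ergodic because all orbits of $\Gamma$ on the index set are infinite.

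Let $E$ join $x$ to $xs$ whenever $s\in S_i$ and $x(H_i)=1$. Then $|E|\le p\sum_i|S_i|$, and $xH_i$ lies in one component of $E$ whenever $x(H_i)=1$. If $\gamma=h_1\cdots h_m$ with $h_i\in H_i$, then $x$ is connected to $x\gamma$ provided that $x(h_1\cdots h_{i-1}H_i)=1$ for every $i$. This event has probability $p^m$.

Consider the Hilbert space of measurable functions $\xi(x,C)$, where $C$ ranges over the components of $E$ in $x\Gamma$, with
$$\|\xi\|^2:=\int_X\sum_C|\xi(x,C)|^2\,d\mu(x).$$
The group acts unitarily by $(\gamma\xi)(x,C):=\xi(x\gamma,C)$. The unit vector $\xi_0(x,C):=\mathbf 1_{\{x\in C\}}$ satisfies $\langle\gamma\xi_0,\xi_0\rangle\ge p^m$ for all $\gamma$. Therefore the element $\xi$ of least norm in the closed convex hull of $\Gamma\xi_0$ is invariant, non-negative and non-zero.

By ergodicity, for almost every $x$ the function $\xi(x,\cdot)$ is non-zero and attains its maximum at exactly $n$ components, where $n$ is a finite constant. By invariance, these components depend only on the orbit of $x$. Using an enumeration of $\Gamma$, choose points $f_1(x),\dots,f_n(x)$ measurably, one in each of them.

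Let $B$ be a set of measure less than $p/n$ that meets almost every orbit. Add to $E$ the edges $\{x,f_1(x)\}$ for all $x$, and the edges $\{x,f_t(x)\}$ for $x\in B$ and $t\le n$. The resulting graph connects almost every orbit and has cost at most $1+p\big(1+\sum_i|S_i|\big)$. Now let $p\downarrow0$. ∎

We remark that this argument gives a second proof for boundedly generated groups. Perform Bernoulli($p$) site percolation on $\Gamma=\langle g_1\rangle\cdots\langle g_m\rangle$, and join consecutive open sites along every coset of every $\langle g_i\rangle$. This costs at most $mp$ and connects any two sites with probability at least $p^{m+1}$. Thus the Bernoulli action on $[0,1]^\Gamma$ has cost 1, and by Abért and Weiss (2013) no free action costs more.

## §4. Identities

**Lemma 4.1.** *Let $P$ be an infinite proper fine subgroup of any group $G$. Then $P\cap uPu^{-1}$ is finite for every $u\notin P$, so the normal core $C:=\bigcap_{u\in G}uPu^{-1}$ is finite. Furthermore, let*
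$$w(z)=g_0z^{e_1}g_1\cdots z^{e_r}g_r, \tag{4.1}$$
*where $r\ge1$, $e_j=\pm1$ and $g_j\in G$. Suppose that $g_j\notin C$ whenever $0<j<r$ and $e_j\ne e_{j+1}$. Then $w$ takes infinitely many values on $G$.*

*Proof.* In each use of Lemma 3.1, we take $S$ to contain the constants $c_j$ that occur. Note that every $\gamma\in P$ is joined to $1$ by a path of length 2 whose only cone vertex is $P$.

Let $u\notin P$. Lemma 3.1 with $r=1$ and $D=2$ shows that $u^{-1}hu\notin P$ for all but finitely many $h\in P$, since $v_1=u^{-1}P\ne P$. This is the first assertion.

Say that $q$ **moves** a coset $aP$ if $a^{-1}qa\notin P$. Lemma 3.1, applied with $r=D=2$ to $u^{-1}h^{-1}(a^{-1}qa)hu$, gives the following.

$(*)$ If $q$ moves $aP$ and $u\notin P$, then $q$ moves $ahuP$ for all but finitely many $h\in P$.

Let $Q$ be the set of $g_j$ with $0<j<r$ and $e_j\ne e_{j+1}$. Choose a coset $aP$ that is moved by as many elements of $Q$ as possible. We claim that all of them move it.

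Suppose instead that $q\in Q$ and $q':=a^{-1}qa\in P$. Since $q'\notin C$, there is some $u$ with $q'\notin uPu^{-1}$, and necessarily $u\notin P$. For $h\in P$, the element $q$ fixes $ahuP$ exactly when $h^{-1}q'h$ lies in the finite set $P\cap uPu^{-1}$. This never happens for $h$ in the centralizer of $q'$ in $P$. If that centralizer is finite, then it happens for only finitely many $h$. In either case, $q$ moves $ahuP$ for infinitely many $h$. By $(*)$, one of these cosets is moved by more elements of $Q$ than $aP$ is. This contradiction proves the claim.

Fix $u\notin P$. The map $h\mapsto ahuP$ is finite-to-one on $P$. By $(*)$, we can therefore choose a coset $bP$ that is moved by all of $Q$ and differs from all the cosets $g_j^{\pm1}aP$.

Substitute $z=ahb^{-1}$ with $h\in P$. Then $w(z)=c_0h^{e_1}c_1\cdots h^{e_r}c_r$, where the $c_j$ do not depend on $h$. For $0<j<r$, the constant $c_j$ equals
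$$b^{-1}g_ja,\qquad b^{-1}g_jb,\qquad a^{-1}g_ja,\qquad a^{-1}g_jb$$
according as $(e_j,e_{j+1})$ is $(1,1)$, $(1,-1)$, $(-1,1)$ or $(-1,-1)$. By the choice of $a$ and $b$, it does not lie in $P$.

Given a finite set $T\subset G$, include $T$ in $S$ and apply Lemma 3.1 with $D=1$. A path of length at most 1 between group vertices visits no cone vertex. Hence $w(ahb^{-1})\notin T$ for all but finitely many $h\in P$. ∎

*Proof of Theorem 1.4.* Suppose that all three properties fail, and fix an action with $c(\Gamma)>1$.

Let $N$ be the union of the finite normal subgroups of $\Gamma$. It is a locally finite normal subgroup, hence amenable. If it were infinite, then by Theorem 1.1 it would lie in the core of a proper fine subgroup, contrary to Lemma 4.1. So $N$ is finite.

Since (2) fails, $\Gamma/N$ has a mixed identity. Write it in reduced form and lift its coefficients to $\Gamma$. This gives a word $w$ as in (4.1) such that $w(\Gamma)\subseteq N$, and $g_j\notin N$ whenever $0<j<r$ and $e_j\ne e_{j+1}$. The core of an infinite proper fine subgroup would be finite, hence contained in $N$. Lemma 4.1 therefore shows that $\Gamma$ has no such subgroup. By Theorem 1.1 with $k=1$,
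$$c(H)\ge c(\Gamma)>1\quad\text{for every infinite }H\le\Gamma. \tag{4.2}$$

In particular, all amenable subgroups of $\Gamma$ are finite. So there is no infinite ascending chain of finite subgroups, and every finite subgroup lies in a maximal one. Since (3) fails, there are maximal finite subgroups $H_n$ with $|H_n|\ge n$.

Let $G\supseteq\Gamma$ be the ultrapower of $\Gamma$ along a non-principal ultrafilter on $\mathbb N$, and let $P\le G$ be the ultraproduct of the $H_n$. Then $P$ is infinite and proper. Also $w(G)\subseteq N$, since $N$ is finite. If $g\in\Gamma\setminus N$, then $g$ is not in the core of any $H_n$, so there are $u_n$ with $u_n^{-1}gu_n\notin H_n$. Thus $g$ is not in the core of $P$. By Lemma 4.1, $P$ is not fine in $G$.

Lemma 2.1 and a translation now give a finite set $S\subset G$, an integer $\ell$ and an element $\gamma\in G\setminus P$ with the following property. In $K(P;S)$, the cone vertices $P$ and $\gamma P$ are joined by infinitely many paths of length at most $\ell$ whose sets of group vertices are disjoint.

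Fix $\epsilon$ and take $M=M(\epsilon,\ell)$ of these paths. This configuration is described by finitely many equations, inequations, memberships in $P$ and non-memberships in $P$. It therefore occurs in some coordinate $n$. That is, there are $S_n\subset\Gamma$ with $|S_n|\le|S|$ and $\gamma_n\in\Gamma\setminus H_n$ such that $H_n$ and $\gamma_nH_n$ are joined in $K(H_n;S_n)$ by $M$ paths of length at most $\ell$ with disjoint sets of group vertices. Apply Lemma 2.2 to these sets to obtain $B$ and $Z$.

Form the graph on $X$ that consists of

- a measurably chosen spanning tree of every $H_n$-orbit;
- the edges $\{b,bs\}$ for $b\in B$ and $s\in S_n$;
- the edges $\{x,x\gamma_n\}$ for $x\in Z$.

Its cost is at most $1+(|S|+1)\epsilon$. It connects almost every $x$ to all of $xH_n$. It also connects $x$ to $x\gamma_n$, directly if $x\in Z$ and along one of the $M$ paths otherwise. Hence
$$c\big(\langle H_n,\gamma_n\rangle\big)\le1+(|S|+1)\epsilon .$$
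This subgroup is infinite by the maximality of $H_n$, and $S$ does not depend on $\epsilon$. For small $\epsilon$, this contradicts (4.2). ∎

*Proof of Corollary 1.5.* Every non-trivial group $G$ with a law has a mixed identity. Indeed, for $s\ne1$, the elements $z$ and $szs^{-1}$ freely generate a free subgroup of $G*\langle z\rangle$, and we may substitute independent elements of that subgroup into the law. So property (2) of Theorem 1.4 fails.

Property (3) fails too. A group of infinite exponent has an infinite cyclic subgroup or finite cyclic subgroups of unbounded order. A residually finite group of finite exponent is locally finite, hence amenable, by the solution of the restricted Burnside problem (Zelmanov (1991)). An infinite 2-group has an infinite abelian subgroup by Held (1966). Thus (1) holds. ∎
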